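\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,bm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\DN}{\operatorname{DN}}
\newcommand{\Vren}{\operatorname{Vol}^{\rm ren}}
\newcommand{\cc}{\boldsymbol{c}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\R}{\mathbb R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Non-uniqueness of Poincar\'e--Einstein fillings]
{Non-Uniqueness of Poincar\'e--Einstein Fillings\\ on the Four-Ball}
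\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Poincar\'e--Einstein metric on the four-ball is not determined by its conformal infinity. For every $n$ there is a non-empty open set of conformal classes of positive Yamabe type on the three-sphere, each of which bounds at least $n$ Poincar\'e--Einstein metrics on the ball. These metrics have pairwise distinct renormalized volumes and pairwise distinct Dirichlet-to-Neumann tensors. Thus the non-linear Dirichlet-to-Neumann map of the ball is multivalued, with no bound on its number of branches. The main step is an asymptotic formula for one component of the Dirichlet-to-Neumann tensor of a torus-symmetric filling along a long flat piece of its boundary.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact four-manifold with interior $M_+$ and boundary $\Sigma$. A metric $g^o$ on $M_+$ is {\it Poincar\'e--Einstein} if
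$$
Ric^{g^o}=-3g^o
$$
and $s^2g^o$ extends to a smooth metric on $M$, where $s$ is a defining function for $\Sigma$. These extensions induce a conformal class $\cc_\Sigma$ on the boundary. We call $g^o$ a {\it filling} of $\cc_\Sigma$, or of any metric in it, and we identify fillings that differ by a diffeomorphism fixing $\Sigma$ pointwise.

Each $\bar g\in\cc_\Sigma$ singles out a defining function $r$ near $\Sigma$ for which
\begin{equation}\label{FG}
r^2g^o=dr^2+\bar g-r^2\bar P+\tfrac16\, r^3\DN+\,\cO(r^4)\, ;
\end{equation}
see~\cite{GL,FG}. Here $\bar P$ is the Schouten tensor of $\bar g$. The trace-free tensor $\DN$ is the {\it Dirichlet-to-Neumann tensor} of the filling. Anderson~\cite{A1} showed that, up to a constant factor, it is the gradient of the renormalized volume
\begin{equation}\label{vol}
\Vren=\frac{4\pi^2}{3}\chi(M)-\frac1{24}\int_{M_+}|W^{g^o}|^2\,d\!\operatorname{Vol}^{g^o}.
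\end{equation}
It is also a multiple of a component of the Cotton tensor of the compactified metric. Blitz, Gover, Kopi\'nski and Waldron~\cite{BGKW} found the corresponding conformal hypersurface invariants in all even dimensions.

Graham's {\it Dirichlet-to-Neumann map}~\cite{Gr} is the assignment $\cc_\Sigma\mapsto\DN$. As noted in~\cite{BGKW}, it is a map only when the boundary data determine exactly one filling on $M$. For $M=\mathbb B^2\times \mathbb S^2$ this fails by work of Hawking and Page~\cite{HP}, and for $M=\mathbb B^2\times T^2$ by work of Anderson~\cite{A2}. The basic case, however, is the ball:
$$
M=\mathbb B^4\, ,\qquad \Sigma=\mathbb S^3\, .
$$

Here the known results have been positive. Graham and Lee~\cite{GL} filled all classes near the round one. Anderson~\cite{A3} set up a degree theory for classes of positive Yamabe type, in which the ball has degree one. Building on work of Chang and Ge~\cite{CG}, Loren~\cite{Lo} and Mazurowski, Wang, Yao and Zhou~\cite{MWYZ} recently gave proofs of the compactness that this theory requires, and so of existence for every such class. The filling is unique for the round class~\cite{AD,Q,LQS} and for nearby classes~\cite{CGQ}. There are further uniqueness theorems for homogeneous boundaries~\cite{Li} and under curvature pinching~\cite{CG}. To our knowledge, no conformal class on $\mathbb S^3$ was known to have two fillings on the ball.

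Our main theorem answers the uniqueness question in the negative.

\begin{theorem}\label{main}
For every $n\geq1$ there is a non-empty $C^\infty$-open set of conformal classes of positive Yamabe type on $\mathbb S^3$, each of which has at least $n$ Poincar\'e--Einstein fillings on $\mathbb B^4$ with pairwise distinct renormalized volumes. These fillings are pairwise non-isometric, and their Dirichlet-to-Neumann tensors are pairwise distinct.
\end{theorem}

\noindent
So the Dirichlet-to-Neumann map of the ball is not single-valued, even for generic positive boundary data. One cannot replace $n$ by infinity, because by compactness a generic positive class has finitely many fillings.

The theorem is deduced from a statement about explicit boundary metrics. Fix a smooth concave function $f:[0,\infty)\to[0,1]$ with $f(x)=\sin x$ near $0$ and $f=1$ on $[2,\infty)$. For $\ell\geq1$ and $\Phi\in C^\infty_c(-1,1)$ define a smooth metric on $\mathbb S^3$ by
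\begin{equation}\label{family}
\begin{gathered}
\bar g_{\ell,\Phi}=dx^2+a^2d\theta_1^2+b^2d\theta_2^2\, ,\qquad |x|\leq\ell+2\, ,\\
a=f(\ell+2+x)\,e^{\Phi(x/\ell)}\, ,\qquad b=f(\ell+2-x)\,e^{-\Phi(x/\ell)}\, .
\end{gathered}
\end{equation}
This is a long cylinder over a torus, with the first circle capped off on the left and the second on the right.

\begin{theorem}\label{explicit}
Let $I_0<\dots<I_n$ be disjoint closed intervals of positive length in $(-1,1)$, and let $\Phi\in C^\infty_c(-1,1)$ equal $(-1)^i$ on $I_i$. Let $\tau>0$ be sufficiently small and let $\varepsilon>0$. Then for all sufficiently large $\ell$, the metric $\bar g_{\ell,\tau\Phi}$ has positive Yamabe type and has $O(2)\times O(2)$-invariant fillings $g^o_1,\dots,g^o_n$ on $\mathbb B^4$ such that, for $x\in\ell I_i$, the Dirichlet-to-Neumann tensor of $g^o_j$ obeys
$$
\Big|\DN_{xx}-\frac{16}{27a^3}\Big|<\varepsilon\ \text{ if } i<j\, ,\qquad
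\Big|\DN_{xx}-\frac{16}{27b^3}\Big|<\varepsilon\ \text{ if } i\geq j\, .
$$
\end{theorem}

The mechanism is as follows. Beneath a long flat piece of the boundary, one of the two circles must shrink to zero, as in the AdS soliton of Horowitz and Myers~\cite{HM}. On the ball, the first circle shrinks on the left, the second shrinks on the right, and the two regimes meet in a wall. We prove that the {\it pressure} $\DN_{xx}$ is asymptotically determined by the radius of the shrinking circle (Proposition~\ref{pressure}). But the pressure is constant along a flat piece. Hence the wall cannot cross a long flat piece on which $a\neq b$. A degree argument then traps a wall between any two consecutive pieces $\ell I_i$.

This picture is suggested by the domain wall that Aharony, Minwalla and Wiseman~\cite{AMW} constructed numerically, although we do not use their solution. Proposition~\ref{pressure} is related to the uniqueness theorem for the AdS soliton of Galloway, Surya and Woolgar~\cite{GSW}. That theorem assumes a compact spatial infinity and a convexity condition there, and neither is available to us. We use instead a maximum principle for a function that is constant on the soliton (Lemma~\ref{mu}). Comparing a static metric with a model in this way is an established idea; see for example~\cite{CS}.

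Section~\ref{calculus} develops the geometry of symmetric fillings. Section~\ref{branches} computes the pressure and proves both theorems. The results about the moduli space that we import, including the recent compactness theorem, are collected in Theorem~\ref{known}. One computation is deferred to Appendix~\ref{app}.

\subsection{Conventions}
From now on $M=\mathbb B^4$ and $\Sigma=\mathbb S^3\subset\R^2\times\R^2$. The angles $\theta_1,\theta_2$ of the two planes have period $2\pi$, and $G:=O(2)\times O(2)$. A smooth metric on $\Sigma$ is {\it positive} if it has positive Yamabe type. Laplacians are traces of Hessians. A sequence of fillings {\it converges} if, after diffeomorphisms fixing $\Sigma$, their compactifications converge in $C^{6,1/2}(M)$. The letters $c,C$ denote positive constants that may change from line to line. A constant is {\it universal} if it is independent of the filling and of its boundary metric.

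\section{Biaxial Calculus}\label{calculus}

Any $G$-invariant metric on $\Sigma$ has the form $\bar g=dx^2+a^2d\theta_1^2+b^2d\theta_2^2$. Here $x$ runs over a closed interval, $a(x)$ vanishes at its left end, and $b(x)$ vanishes at its right end. A filling of $\bar g$ is {\it biaxial} if every element of $G$ extends to an isometry. Such extensions are unique, so $G$ then acts on $M$.

Let $\cS\subset M_+$ be the common fixed set of the reflections $\theta_1\mapsto-\theta_1$ and $\theta_2\mapsto-\theta_2$, and let $\gamma$ be its induced metric. A finite $2$-group acting on a ball has a mod~$2$ acyclic fixed set~\cite[Chapter III]{Br}. Hence $\cS$ is a complete, totally geodesic open disc. For the same reason, the half-turns in $\theta_1$ and $\theta_2$ act on $\cS$ as reflections in two geodesics that cross once, at a right angle. We call these the {\it $A$-axis} and the {\it $B$-axis}, and their intersection the {\it nut}.

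Along $\cS$ we have $\partial_{\theta_1}=Ae_1$ and $\partial_{\theta_2}=Be_2$, where $e_1,e_2$ are parallel orthonormal normal fields. The fixed set of a half-turn in $M$ is a connected surface, so it equals the fixed set of the corresponding circle. Thus the function $A$ vanishes exactly on the $A$-axis, is odd across it, and has unit gradient there; likewise for $B$. The closure of the quadrant $Q:=\{A>0,\,B>0\}$ meets every orbit, and over $Q$
$$
g^o=\gamma+A^2d\theta_1^2+B^2d\theta_2^2\, .
$$
The closure of $Q$ in $M$ is a triangle whose sides are two half-axes and the $x$-interval. When biaxial fillings converge, so do the $G$-actions, and hence so do $\cS$, $A$ and $B$.

In what follows $\nabla$ and $\Delta$ refer to $\gamma$, and $-k$ is the Gauss curvature of $\gamma$. We write the Einstein condition as $Ric=-\lambda g^o$, with $\lambda=3$ except in one blow-up argument. By the warped product formul\ae\ it reads
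\begin{equation}\label{einstein}
\nabla^2A=A\Big(\frac{\lambda-k}2\gamma+E\Big),\quad
\nabla^2B=B\Big(\frac{\lambda-k}2\gamma-E\Big),\quad
\nabla A\cdot\nabla B=kAB\, ,
\end{equation}
for a smooth trace-free tensor $E$. The norm of the Riemann tensor of $g^o$ is comparable to $\lambda+|k|+|E|$. On $Q$ we set
$$
\alpha=\log A\, ,\quad\beta=\log B\, ,\quad\omega=\alpha+\beta\, ,\quad\psi=\alpha-\beta\, ,\quad q=|\nabla\omega|^2\, ,
$$
and $L_j=\Delta+j\,\nabla\omega\cdot\nabla$. Then $L_1$ is the Laplacian of $g^o$ on invariant functions, and
\begin{equation}\label{basic}
L_1\alpha=L_1\beta=\lambda\, ,\qquad\Delta(AB)=2\lambda AB\, ,\qquad 4k=4\nabla\alpha\cdot\nabla\beta=q-|\nabla\psi|^2\, .
\end{equation}

Where $q>0$, a local holomorphic coordinate on $\cS$ defines operators
$$
D\varphi:=\partial\varphi/\partial\omega\, ,\qquad \bar D\varphi:=\bar\partial\varphi/\bar\partial\omega\, ,
$$
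as quotients of complex derivatives. They do not depend on the coordinate. For real $\varphi$,
\begin{equation}\label{D}
|\nabla\varphi|^2=q|D\varphi|^2,\quad\nabla\varphi\cdot\nabla\omega=q\Re D\varphi,\quad\Delta\varphi=q\bar DD\varphi+(2\lambda-q)D\varphi\, .
\end{equation}
We put $\zeta:=D\psi$. Note that $k\geq0$ exactly when $|\zeta|\leq1$.

\begin{lemma}\label{identities}
On $Q$ we have
\begin{align}
\nabla k&=\tfrac12(\lambda-3k)\nabla\omega-E(\nabla\psi)\, ,&
L_3k&=(\lambda-3k)(\lambda+k)-2|E|^2\, ,\label{keq}\\
\intertext{and, where $q>0$,}
Dq&=2\lambda-\tfrac12q(3+\zeta^2)\, ,&
q\bar D\zeta&=-2\lambda\zeta+\tfrac12q(\zeta-\bar\zeta)\, .\label{qeq}
\end{align}
\end{lemma}

\begin{proof}
By~\eqref{einstein}, $\nabla^2\alpha=\frac{\lambda-k}2\gamma+E-d\alpha^2$ and $\nabla^2\beta=\frac{\lambda-k}2\gamma-E-d\beta^2$. Differentiating $k=\nabla\alpha\cdot\nabla\beta$ gives the first identity.

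By Bochner's formula for $g^o$, the quantity $\frac12L_1k+\lambda k$ is the inner product of the four-dimensional Hessians of $\alpha$ and $\beta$. The directions $e_1,e_2$ contribute $k(q-2k)$ to it. The directions tangent to $\cS$ contribute
$$
\tfrac12(\lambda-k)^2-|E|^2-\tfrac12(\lambda-k)(q-2k)+k^2+E(\nabla\psi,\nabla\omega)\, .
$$
Eliminating the last term with the first identity gives the second.

Next, $\nabla^2\omega=(\lambda-k)\gamma-\frac12(d\omega^2+d\psi^2)$, so $Dq=2\lambda-2k-q-q\zeta\Re\zeta$. Since $4k=q(1-|\zeta|^2)$, this is the third identity. The fourth is $L_1\psi=0$, rewritten using~\eqref{D}.
\end{proof}

The function in the next lemma is identically $1$ on the AdS soliton
$$
V^{-1}dR^2+\tfrac49V\,d\theta_1^2+R^2(dx^2+d\theta_2^2)\, ,\qquad V=R^2-R^{-1}\, .
$$

\begin{lemma}\label{mu}
Let $\lambda=3$. Where $q>3$, put
$$
\sigma:=\sqrt{1-3/q}\, ,\qquad\mu:=\tfrac14A^3q^{3/2}(1+\sigma)^2(2\sigma-1)\, .
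$$
Then
$$
\Delta\mu\geq\Big(1-\frac{6|\zeta|}{q\sigma}\Big)\sqrt q\,|\nabla\mu|\, .
$$
\end{lemma}

\noindent
The proof is the computation in Appendix~\ref{app}.

\subsection{Admissible fillings}
We call a biaxial filling {\it admissible} if $k>0$ on $\cS$. Hyperbolic space is admissible, since it has $k=1$.

\begin{lemma}\label{clopen}
An admissible filling has $q>3$ on $Q$. Among biaxial fillings, admissibility is both an open and a closed condition.
\end{lemma}

\begin{proof}
We have $q=|\nabla\alpha|^2+|\nabla\beta|^2+2k\geq4k>0$. Thus $q\to\infty$ at the axes. Also $\liminf q\geq4$ at infinity, where $k\to1$. So if $\inf q<4$, the infimum is attained in $Q$. There~\eqref{qeq} gives $12=q(3+\Re\zeta^2)<4q$.

Openness holds because $k\to1$ at infinity, uniformly along convergent sequences. A limit of admissible fillings has $k\geq0$ and $q\geq3$. Since $E$ is trace-free, \eqref{keq} gives
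$$
q|E|^2\geq|E|^2|\nabla\psi|^2=2\big|\tfrac32(1-k)\nabla\omega-\nabla k\big|^2\geq\tfrac92(1-k)^2q-6\sqrt q\,|1-k||\nabla k|\, ,
$$
and therefore
$$
L_3k\leq12k(1-k)+4\sqrt3\,|1-k||\nabla k|\, .
$$
Now $L_3$ is the Laplacian of the eight-dimensional metric $\gamma+A^2g_{\mathbb S^3}+B^2g_{\mathbb S^3}$. This metric extends smoothly over the axes and the nut, by the parity and unit gradient properties of $A$ and $B$. So does the even function $k$. As $k$ is not identically zero, the strong maximum principle gives $k>0$.
\end{proof}

We shall twice pass to a limit in the following way. Take admissible fillings, possibly with $\gamma$, $A$ and $B$ multiplied by constants, whose curvatures are uniformly bounded. Take base points in $\overline Q$ at which $|A|+|\nabla A|$ and $|B|+|\nabla B|$ are bounded above and below. The Einstein condition bounds all derivatives of curvature. The surfaces $\cS$ are simply connected and negatively curved, so their injectivity radii are infinite. Along geodesics, $A$ and $B$ solve the linear equations~\eqref{einstein}. Hence a subsequence converges smoothly on compact sets to a complete, simply connected solution $(\cS,\gamma,A,B)$ of~\eqref{einstein}, with $k\geq0$ and with $k$ and $E$ bounded.

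In the limit, neither $A$ nor $B$ vanishes together with its gradient. Their zero sets are therefore the limits of the axes, and each is a geodesic or is empty. If both are non-empty then they cross, because in non-positive curvature the legs of a right triangle are no longer than its hypotenuse. So the limiting set $Q=\{A>0,\,B>0\}$ is a plane, a half-plane or a quadrant.

\begin{proposition}\label{curvature}
The Riemann tensor of an admissible filling is bounded by a universal constant.
\end{proposition}

\begin{proof}
Otherwise, rescale at points of maximal curvature and take a limit as above. It has $\lambda=0$ and $k\geq0$, and $(k,E)\neq0$ at the base point. We show that $k\equiv0$ on $Q$. Then~\eqref{keq} gives $E\equiv0$ there, which is a contradiction.

Where $q>0$, Equation~\eqref{qeq} and $|\zeta|\leq1$ give
\begin{equation}\label{logq}
|D\log q|\leq2\, ,\qquad\Re D\log q\leq-1\, .
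\end{equation}
In particular $|\nabla q^{-1/2}|\leq1$. So either $q\equiv0$, in which case $k\equiv0$, or $q>0$ on all of $Q$.

In the second case we use Weyl's coordinates. The function $\varrho:=AB$ is harmonic, so it is the imaginary part of a holomorphic function $w=v+i\varrho$ on $\cS$. On $Q$ we have $q\gamma=|dw|^2/\varrho^2$. Along a path of finite $q\gamma$-length, $\omega$ and $\log q$ stay bounded by~\eqref{logq}. Such a path has finite $\gamma$-length and converges in $Q$. Thus $q\gamma$ is complete, and $w$ maps $Q$ diffeomorphically onto the upper half-plane.

By~\eqref{logq}, $q\geq c/\varrho$ as $\varrho\to0$ along each vertical line. The preimage of that end of the line therefore has finite $\gamma$-length and terminates on $\partial Q$. Near its endpoint, $w$ is a local coordinate on $\cS$, except at a corner of $Q$, where $\sqrt{w-v_0}$ is one for a real constant $v_0$. Also $v$ is strictly monotone along $\partial Q$. So $w$ identifies $\overline Q$ with the closed half-plane.

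Regard $(\varrho,v)$ as cylindrical coordinates on $\R^3$. The equation $L_1\psi=0$ says that $\psi$ is harmonic off the line $\varrho=0$. Its Euclidean gradient has norm $|\zeta|/\varrho$. Let $\psi_0=\pm\log\varrho$ if $Q$ is a half-plane, and $\psi_0=\pm\operatorname{arsinh}((v-v_0)/\varrho)$ if $Q$ is a quadrant. These functions are harmonic off the line, with gradient of norm exactly $1/\varrho$. Since $A$ and $B$ vanish simply on their axes, $\psi-\psi_0$ is locally bounded on $\R^3$ for the appropriate sign. (At a corner, write $2(w-v_0)=(y_1+iy_2)^2$; then $\psi_0=\pm\log(y_1/y_2)$.)

Hence $\psi-\psi_0$ is an entire harmonic function whose gradient is at most $2/\varrho$. The averages of $1/\varrho$ over large balls tend to zero, so by the mean value property this gradient vanishes. Thus $|\zeta|\equiv1$, that is, $k\equiv0$.
\end{proof}

Consequently $|\nabla^2A|\leq C|A|$. Let $d_A$ be the distance to the $A$-axis. Along a unit speed geodesic on which $A>0$ we have $\alpha''+(\alpha')^2\leq C$, so Riccati comparison gives
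\begin{equation}\label{riccati}
|\nabla\alpha|\leq C(1+1/d_A)\, .
\end{equation}
Integrating away from the axis, where $|\nabla A|=1$, we find a universal $\delta>0$ such that on $Q$
\begin{equation}\label{tube}
d_A\leq2\delta\quad\Longrightarrow\quad\tfrac12d_A<A<2d_A\ \text{ and }\ \big||\nabla A|-1\big|\leq CA^2\, .
\end{equation}
The same statements hold for $B$. Together they give
\begin{equation}\label{qbound}
q\leq C(1+A^{-2}+B^{-2})\, .
\end{equation}

\subsection{Descending lines}
Fix an admissible filling. Near an interior point $x$ of the boundary interval, a positive multiple of $-\nabla\omega$ extends smoothly to the boundary, where it equals $\partial_r$. So exactly one integral curve of $-\nabla\omega$ issues from $x$. We call it the {\it descending line} of $x$. Since $\nabla\alpha\cdot\nabla\omega=|\nabla\alpha|^2+k>0$, and likewise for $\beta$, both $A$ and $B$ decrease along it.

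The function $A^2+B^2$ is proper on $\cS$, so the line eventually stays in a compact set. The only critical point of $AB$ in $\overline Q$ is the nut. Hence the line either meets the $A$-axis transversally away from the nut, or meets the $B$-axis in that way, or converges to the nut. We say accordingly that $x$ has {\it type~$A$}, has {\it type~$B$}, or is {\it central}.

\begin{lemma}\label{types}
\begin{enumerate}[\rm(i)]
\item Having type $A$ is an open condition on the pair $(g^o,x)$, and so is having type $B$.
\item If $x$ has type $A$ or is central, then all points to its left have type $A$. If $x$ has type $B$ or is central, then all points to its right have type $B$.
\item On a line of type $A$ we have $\big||\nabla A|-1\big|\leq CA^2$ wherever $A\leq\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Transversality gives (i). The nut is a non-degenerate saddle of $AB$ with a single separatrix in $Q$, so at most one point is central. Distinct lines are disjoint and each separates the triangle $Q$, which gives (ii). For (iii), the part of the line on which $A\leq\delta$ is connected and ends on the $A$-axis. By~\eqref{tube} it cannot reach $d_A=2\delta$, so~\eqref{tube} applies all along it.
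\end{proof}

\section{Branches of the Dirichlet-to-Neumann Map}\label{branches}

\subsection{Plateaus}
A {\it plateau} of $\bar g$ is a closed $x$-interval on which the {\it radii} $a$ and $b$ are constant. Fix an admissible filling and a plateau $[-L,L]$. Define functions $t$ and $u$ on $Q$ by
\begin{equation}\label{tu}
A=\frac at\,e^{u/2}\, ,\qquad B=\frac bt\,e^{-u/2}\, ,
\end{equation}
so that $\omega=\log(ab/t^2)$ and $u=\psi-\log(a/b)$. Extend $x$ to be constant along descending lines. Then $(t,x)\in(0,\infty)\times[-L,L]$ are coordinates on the region swept out by the lines from the plateau. They are smooth up to $t=0$, and
\begin{equation}\label{lapse}
\gamma=\frac4{qt^2}\big(dt^2+N^2dx^2\big)\, ,\qquad t\,\partial_t\log N=3\Big(1-\frac4q\Big)\, ,\qquad N|_{t=0}=1\, .
\end{equation}
The equation for $N$ is $\Delta(AB)=6AB$. The equation $L_1\psi=0$ becomes $\cP u=0$, where
$$
\cP:=t^2\partial_t^2+\Big(1-\frac{12}q\Big)t\,\partial_t+t^2N^{-1}\partial_x\big(N^{-1}\partial_x\,\cdot\,\big)\, .
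$$
We note that $u|_{t=0}=0$ and
\begin{equation}\label{powers}
\cP t^s=s\Big(s-\frac{12}q\Big)t^s\, ,\qquad4|\zeta|^2=t^2\big(u_t^2+N^{-2}u_x^2\big)\, .
\end{equation}

Put $m:=t^{-3}(q-4)$. By~\eqref{qeq} we have $Dm=-\frac12qt^{-3}\zeta^2$, so
\begin{equation}\label{dm}
|m_t|\leq qt^{-4}|\zeta|^2\, ,\qquad|m_x|\leq Nqt^{-4}|\zeta|^2\, .
\end{equation}
On the plateau $\bar P=0$. As $\DN$ is trace-free, \eqref{FG} gives $\zeta=\cO(r^3)$ and
$$
\omega=\log(ab/r^2)-\tfrac1{12}r^3\DN_{xx}+\,\cO(r^4)\, ,\qquad q=4+r^3\DN_{xx}+\,\cO(r^4)\, .
$$
Hence $m|_{t=0}=\DN_{xx}$. By~\eqref{dm} this is constant along the plateau. We call this constant the {\it pressure} $p$.

The next estimate is independent of the boundary metric outside the plateau.

\begin{lemma}\label{collar}
There is a universal $C$ such that, if $a,b\geq\frac12$ and $|x|\leq L-3$, then $|p|\leq C$, $|\log N|\leq Ct$ for all $t$, and
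$$
|u|+|\zeta|\leq Ct^2\, ,\qquad|m-p|\leq Ct\qquad\text{for }t\leq1\, .
$$
\end{lemma}

\begin{proof}
Consider
$$
\Theta:=t^{-1}\big(|\zeta|+|1-4/q|\big)\, .
$$
This function is continuous, vanishes at $t=0$, and is at most $2/t$.

\smallskip\noindent{\it Step 1.}
Suppose that $\Theta\leq\Theta_0$ for $|x|\leq R$, and let $T\geq1$. In this step constants depend only on $\Theta_0$ and $T$. We claim that, for $t\leq T$ and $|x|\leq R-2T$,
\begin{equation}\label{linear}
(|u|+|\zeta|)(t,x)\leq Ct^2\sup\big\{|u(t',x')|:\ t'\leq2T,\ |x'-x|\leq2T\big\}\, .
\end{equation}
By~\eqref{lapse} and~\eqref{dm}, $|\partial_t\log N|\leq3\Theta_0$ and $|\partial_t\partial_x\log N|\leq4N\Theta_0^2$. So $\log N$ and its first derivatives are bounded for $t\leq2T$, and there
\begin{equation}\label{lateral}
|\cP(x-x_1)^2|\leq Ct^2(1+|x-x_1|)\, .
\end{equation}
For $t\leq t_1:=\min\{1,1/(5\Theta_0)\}$ we have $q\leq5$, so $\cP t^2\leq-\frac45t^2$. For large $C$, the function $(x-x_1)^2+Ct^2$ is therefore a supersolution on the box $t\leq t_1$, $|x-x_1|\leq1$. It is at least $1$ on the three sides other than $t=0$. The maximum principle, evaluated at $x=x_1$, gives the bound for $u$ when $t\leq t_1$. For $t\geq t_1$ that bound is trivial. The bound for $\zeta$ follows from the interior gradient estimate on boxes of size $t/2$.

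\smallskip\noindent{\it Step 2.}
We claim that $\Theta$ is universally bounded for $|x|\leq L-1$. Suppose instead that it is unbounded along a sequence of fillings, at points with second coordinate $x_0$. In each filling choose a point maximizing $(1-|x-x_0|)\Theta$ over $|x-x_0|\leq1$. Multiplying $\bar g$ by a constant scales $t,x,a,b$ and $1/\Theta$ by the same factor. After such a scaling and a translation of $x$, we have
$$
\Theta(t_*,0)=1\, ,\qquad\Theta\leq2\ \text{ for }|x|\leq R\, ,\qquad R,a,b\to\infty\, .
$$
Necessarily $t_*\leq2$.

Fix $T\geq2$. Since $|u_t|\leq\min\{4,2/t\}$, we have $|u|\leq4+2\log T$ for $t\leq T$ and $|x|\leq R$. By~\eqref{tu}, $A$ and $B$ tend to infinity uniformly on this region. So far along the sequence, \eqref{qbound} gives $q\leq C_0$ there, with $C_0\geq6$ universal. Put $s=6/C_0$. Then $\cP t^s\leq-s^2t^s$. By~\eqref{lateral}, for large $R$ and any $|x_1|\leq R/2$, the function
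$$
(4+2\log T)\Big[(t/T)^s+4(x-x_1)^2/R^2\Big]
$$
is a supersolution on the box $t\leq T$, $|x-x_1|\leq R/2$. It dominates $|u|$ on the boundary of the box. Hence $|u(t,x_1)|\leq(4+2\log T)(t/T)^s$.

As $T$ is arbitrary, $u\to0$ uniformly on bounded sets of $(t,x)$. By~\eqref{linear} the same is true of $t^{-2}\zeta$, and by~\eqref{dm} it is true of $m_t$. Since $|m(T,0)|\leq C_0T^{-3}$ eventually, for each $T$, it follows that $m(\,\cdot\,,0)\to0$ uniformly for $t\leq2$. Thus $\Theta(t_*,0)\to0$, a contradiction.

\smallskip
Now~\eqref{lapse} bounds $\log N$. Also $|u_t|\leq2\Theta$, so Step 1 with $T=1$ bounds $u$ and $\zeta$. For $t\leq1$, Equations~\eqref{tu} and~\eqref{qbound} then bound $q$, and~\eqref{dm} bounds $m_t$. This gives the statements about $m$ and $p$.
\end{proof}

\subsection{The pressure}

\begin{proposition}\label{pressure}
Given $a,b\geq\frac12$ and $\varepsilon>0$, there is an $L_0$ with the following property. Suppose that an admissible filling has a plateau with radii $a,b$ and length at least $L_0$, all of whose points have type $A$. Then
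$$
\Big|p-\frac{16}{27a^3}\Big|<\varepsilon\, .
$$
If instead all points have type $B$, the same holds with $b$ in place of $a$.
\end{proposition}

\begin{proof}
By symmetry it suffices to treat type $A$. Take a sequence of such fillings with plateaus $[-L,L]$, where $L\to\infty$, and with pressures converging to some $p$. We must show that $p=16/(27a^3)$. Constants may now depend on $a$ and $b$.

At the base points $(t,x)=(1,0)$, the functions $A$ and $B$ are bounded above and below and have bounded gradients. So we may pass to a limit $(\cS,\gamma,A,B)$ without rescaling, and define $t$ and $u$ on the limiting set $Q$ by~\eqref{tu}. Any compact subset of $Q$ is joined to the base point by paths of bounded length on which $q$ and $t^{\pm1}$ are bounded. By~\eqref{lapse} and Lemma~\ref{collar}, $x$ changes by a bounded amount along the corresponding paths in the sequence. So every compact subset of $Q$ eventually lies in the region $|x|\leq L-3$.

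Therefore the following hold throughout $Q$, in addition to $q\geq3$ and $|\zeta|\leq1$:
\begin{enumerate}[(a)]
\item if $t\leq1$, then $|u|+|\zeta|\leq Ct^2$ and $|t^{-3}(q-4)-p|\leq Ct$;
\item if $t\geq1$, then $A,B\leq C$, because $A$ and $B$ decrease along descending lines;
\item if $A<\delta$, then $\big||\nabla A|-1\big|\leq CA^2$, by Lemma~\ref{types}(iii).
\end{enumerate}

By (a) and (b), a subset of $Q$ on which $\omega$ is bounded has $A^{\pm1}$ and $B^{\pm1}$ bounded. On such a set $q$ is bounded by~\eqref{qbound}, and the distance to $\partial Q$ is bounded below. We may therefore use the Omori--Yau principle in the following form. If a smooth function $F$ is bounded above and has a maximizing sequence along which $\omega$ is bounded, then along a nearby maximizing sequence $|\nabla F|\to0$ and $\limsup\Delta F\leq0$.

\smallskip\noindent{\it Step 1: $|\nabla\beta|\leq C$.}
If $B$ had a zero on $\cS$, it would have one at a point of $\partial Q$ where $A>0$. A gradient line of $AB$ enters $Q$ transversally at that point. Far along the sequence, a nearby gradient line would then end on the $B$-axis and pass through the region $|x|\leq L-3$. This contradicts the hypothesis on types. So $B>0$ on the complete surface $\cS$, and the Riccati comparison used for~\eqref{riccati} bounds $\nabla\beta$.

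\smallskip\noindent{\it Step 2: $u\leq0$.}
By Step 1, for small $s>0$ we have
$$
L_1B^{-s}=s\big(s|\nabla\beta|^2-3\big)B^{-s}\leq-sB^{-s}\, .
$$
For $\eta>0$ put $F=u-\eta B^{-s}$, so that $L_1F\geq\eta sB^{-s}$. By (a) and (b), $F$ is bounded above. Suppose that $\sup F>0$. Along a maximizing sequence, $t$ is bounded below by (a), so $A,B\leq C$. Then $F>0$ bounds $B$ from below, and $u>0$ bounds $A$ from below. So $\omega$ is bounded, and the Omori--Yau principle contradicts $L_1F\geq c>0$. Letting $\eta\to0$ gives $u\leq0$.

\smallskip\noindent{\it Step 3: the two limits of $\mu$.}
By Step 2, $A\leq a/t$. So by (c), Step 1 and the bound on $k$,
$$
A^2q=|\nabla A|^2+A^2\big(2k+|\nabla\beta|^2\big)=1+\cO(t^{-2})\qquad\text{as }t\to\infty\, .
$$
In particular $1/q=\cO(t^{-2})$. As $t\to0$, (a) gives $tA\to a$, $q\to4$ and $t^{-3}(2\sigma-1)\to\frac38p$. Hence, uniformly,
\begin{equation}\label{limits}
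\mu\to1\ \text{ as }\omega\to-\infty\, ,\qquad\mu\to\mu_\infty:=\tfrac{27}{16}a^3p\ \text{ as }\omega\to+\infty\, .
\end{equation}

By~\eqref{qeq}, $\Re Dq\geq-2(q-3)$. So $(q-3)e^{2\omega}$ is non-decreasing along the gradient lines of $\omega$. Together with the behavior of $q$ at both ends, this shows that $q\geq3+c$ on $Q$. Thus $\sigma$ is bounded below and $\mu$ is bounded. Lemma~\ref{mu} gives
\begin{equation}\label{muineq}
\Delta\mu\geq\big(1-\varpi(\omega)\big)\sqrt q\,|\nabla\mu|\, ,\qquad\varpi(\omega):=Ce^{-|\omega|}\, .
\end{equation}

\smallskip\noindent{\it Step 4: $\mu_\infty=1$.}
Define functions $\chi_\pm(\omega)$ by $\chi_\pm(0)=0$ and $\chi_\pm'=\pm\exp\big(\mp\int_0^\omega\varpi\big)$. Then $\chi_\pm''=-\varpi|\chi_\pm'|$. As $\varpi$ is integrable, $|\chi'_\pm|$ is bounded above and below. Since $|\Delta\omega|=|6-q|\leq q-c$, we have
\begin{equation}\label{chi}
\Delta\chi_\pm\leq(1-\varpi)\sqrt q\,|\nabla\chi_\pm|-c\, .
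\end{equation}

For $\eta>0$ and $\omega_0\in\R$, consider $F=\mu-\eta\chi_\pm$ on the set $\{\pm(\omega-\omega_0)\geq0\}$. It tends to $-\infty$ as $\omega\to\pm\infty$, and its gradient is bounded where $\omega$ is bounded. Suppose that its supremum exceeds its supremum over $\{\omega=\omega_0\}$. Then a maximizing sequence has bounded $\omega$ and stays away from that level set. But by~\eqref{muineq} and~\eqref{chi}, $|\nabla F|\to0$ implies $\liminf\Delta F\geq\eta c$. This contradicts the Omori--Yau principle.

Letting $\eta\to0$, we find that $\mu\leq\sup_{\omega=\omega_0}\mu$ on both sides of the level set. Letting $\omega_0\to\mp\infty$ in turn, \eqref{limits} gives $\mu\leq1$ and $\mu\leq\mu_\infty$ on $Q$. Both numbers are limiting values of $\mu$, so they are equal.
\end{proof}

\begin{corollary}\label{wall}
Let $a,b\geq\frac12$ with $a\neq b$, and let $\varepsilon>0$. There is an $L_1$ such that, for any admissible filling and any plateau with radii $a,b$ and length at least $L_1$, the midpoint is not central. If the midpoint has type $A$, then $|p-\frac{16}{27}a^{-3}|<\varepsilon$. If it has type $B$, then $|p-\frac{16}{27}b^{-3}|<\varepsilon$.
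\end{corollary}

\begin{proof}
We may assume that $2\varepsilon<\frac{16}{27}|a^{-3}-b^{-3}|$. Take $L_1=3L_0$. If the midpoint has type $A$ or is central, then the left third of the plateau has type $A$ by Lemma~\ref{types}(ii). Proposition~\ref{pressure} gives the first estimate. The second follows in the same way from the right third. A central midpoint would give both estimates for the same constant $p$, which is impossible.
\end{proof}

\subsection{Degrees}
Let $\cE$ be the space of pairs consisting of a metric on $\Sigma$ and a filling of it on $\mathbb B^4$, with compactifications of class $C^{6,1/2}$. Let $\Pi$ be the projection to the boundary metric. We use the following known results.

\begin{theorem}\label{known}
\begin{enumerate}[\rm(i)]
\item The space $\cE$ is a smooth Banach manifold, and $\Pi$ is a smooth Fredholm map of index zero. Fillings of smooth metrics have smooth compactifications {\rm\cite[Theorems 1.2 and 2.3]{A4}}.
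\item There is a constant $c_0\neq0$ with $d\Vren=c_0\int_\Sigma\langle\DN,d\Pi\rangle\,d\!\operatorname{Vol}^{\bar g}$ {\rm\cite{A1}}.
\item The map $(\Pi,\DN)$ is injective and has injective differential {\rm\cite{Bi}, \cite[Proposition 3.1]{A4}}.
\item If smooth metrics $\bar g_i$ converge in $C^\infty$ to a positive metric, then any sequence of fillings of the $\bar g_i$ has a convergent subsequence {\rm\cite[Theorem 2.2]{Lo}}; see also {\rm\cite[Theorem A]{A3}} and {\rm\cite{CG,MWYZ}}.
\item Hyperbolic space is the only filling of a round metric {\rm\cite{AD,Q}}, and it is a regular point of $\Pi$ {\rm\cite{GL}}.
\end{enumerate}
\end{theorem}

\noindent
In (iii), unique continuation gives an isometry near $\Sigma$. It extends to $M_+$ because the metrics are complete and analytic and $M_+$ is simply connected. Both $\Vren$ and $\DN$ are smooth on $\cE$, by~\eqref{vol} and by the Cotton tensor formula for $\DN$ (see~\cite{BGKW}).

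The group $G$ acts on $\cE$, and its fixed set $\cE^G$ consists of the biaxial fillings. Let $H$ be $G$ or a finite subgroup of it. At a point of $\cE^H$ with smooth boundary metric, put
$$
K=\ker d\Pi\, ,\qquad K'=d\DN(K)\, .
$$
By (iii), $K\cong K'$ as representations of $H$. The one-form in (ii) is closed, so $K'$ is $L^2$-orthogonal to the image of $d\Pi$. As the index is zero, that image is exactly the annihilator of $K'$. In particular the cokernel is spanned by smooth tensors, and it is isomorphic to $K$ as a representation.

Now compose $\Pi$ with an equivariant projection onto the image of $d\Pi$, and pair $\DN$ with $K'$. Together these maps form an $H$-equivariant chart with values in a linear representation. So $\cE^H$ is a submanifold near the given point, and the restriction $\Pi^H$ of $\Pi$ is Fredholm of index zero as a map to $H$-invariant metrics.

Let $\bar g$ be positive and $H$-invariant, and let $Z$ be an open and closed subset of the fiber of $\Pi^H$ over $\bar g$. By (iv), $Z$ is compact. It therefore has a mod~$2$ degree $\deg_HZ$ in the sense of Smale~\cite{Sm}. Concretely, choose a finite-dimensional space $\cV$ of smooth $H$-invariant tensors that spans the cokernel of $d\Pi^H$ at all points of $Z$. Near $Z$, the preimage of $\bar g+\cV$ is a manifold of dimension $\dim\cV$, and $\deg_HZ$ is the local mod~$2$ degree of its projection to $\cV$.

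This degree is additive in $Z$. It is constant for an open and closed family of such sets over a path of positive $H$-invariant metrics. If it is non-zero, then any neighborhood of $Z$ contains a filling of each smooth $H$-invariant metric close enough to $\bar g$.

\subsection{Symmetric boundary metrics}

\begin{lemma}\label{yamabe}
There is an $\varepsilon_0>0$ such that $\bar g_{\ell,\Phi}$ is positive whenever $\ell\geq1$ and $\int(\Phi')^2\leq\varepsilon_0$. For each such metric, the set of all admissible fillings has $\deg_G=1$.
\end{lemma}

\begin{proof}
The scalar curvature of a $G$-invariant metric is
\begin{equation}\label{scalar}
\overline{Sc}=-2\Big(\frac{a''}a+\frac{b''}b+\frac{a'b'}{ab}\Big)\, .
\end{equation}
The first eigenfunction of the conformal Laplacian is $G$-invariant. So it suffices to show that $\int\big(8(v')^2+\overline{Sc}\,v^2\big)ab\,dx>0$ for non-zero functions $v(x)$.

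The two caps $|x|\geq\ell$ do not depend on $\ell$ or $\Phi$. On them $\overline{Sc}\geq0$, with strict inequality somewhere. By the Poincar\'e and trace inequalities, the left cap contributes at least $c\,v(-\ell)^2$. For $|x|\leq\ell$ we have $ab=1$, $\overline{Sc}=-2\ell^{-2}\Phi'(x/\ell)^2$, and $v^2\leq2v(-\ell)^2+4\ell\int_{-\ell}^\ell(v')^2$. Thus
$$
\int_{-\ell}^\ell|\overline{Sc}|\,v^2\,dx\leq\varepsilon_0\Big(4v(-\ell)^2+8\int_{-\ell}^\ell(v')^2dx\Big)\, .
$$
Positivity follows for $\varepsilon_0=\min\{c/8,1/2\}$.

Scaling $\Phi$ to zero joins $\bar g_{\ell,\Phi}$ to $\bar g_{\ell,0}$ through positive metrics. Next, interpolate $a$ and $b$ linearly to the radii of the round metric whose $x$-interval has length $2\ell+4$. Throughout, $a$ is concave and non-decreasing, and $b$ is concave and non-increasing. So $\overline{Sc}$ is non-negative by~\eqref{scalar}, and it is not identically zero. The degree statement now follows from Lemma~\ref{clopen} and Theorem~\ref{known}(v).
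\end{proof}

\begin{proof}[Proof of Theorem~\ref{explicit}]
Let $x_i$ be the midpoint of $I_i$, and choose $\eta>0$ with $[x_i-2\eta,x_i+2\eta]\subset I_i$ for all $i$. Fix an even function $\Phi_0\in C^\infty_c(-2\eta,2\eta)$ that equals $1$ on $[-\eta,\eta]$. Take $\tau\leq\log2$ so small that $\tau\Phi$ and $\tau\Phi_0$ satisfy the hypothesis of Lemma~\ref{yamabe}. Then take $\ell$ so large that Corollary~\ref{wall} applies to plateaus of length $2\eta\ell$ with radii $(e^\tau,e^{-\tau})$ or $(e^{-\tau},e^\tau)$.

Let $Z_i$ be the set of admissible fillings of $\bar g_{\ell,\tau\Phi}$ for which $\ell x_i$ has type $A$. By Lemma~\ref{clopen}, Lemma~\ref{types}(i) and Corollary~\ref{wall}, it is open and closed in the fiber of $\Pi^G$. Similarly, let $d_\pm$ be the degree of the set of admissible fillings of $\bar g_{\ell,\pm\tau\Phi_0}$ for which $x=0$ has type $A$.

The diffeomorphism of $\Sigma$ that exchanges the two planes normalizes $G$. It acts by $x\mapsto-x$ and $\theta_1\leftrightarrow\theta_2$. So it exchanges the two metrics $\bar g_{\ell,\pm\tau\Phi_0}$, and it exchanges the two types. Hence $d_-$ is also the degree of the set of admissible fillings of $\bar g_{\ell,\tau\Phi_0}$ for which $x=0$ has type $B$. By Lemma~\ref{yamabe},
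$$
d_++d_-=1\pmod2\, .
$$

Now deform $\Phi$ linearly to $(-1)^i\Phi_0(\,\cdot-x_i)$, and then translate this bump to the origin. All the corresponding boundary metrics are positive. Each has a marked plateau of length $2\eta\ell$ with the same radii. Along the whole path, the admissible fillings for which the midpoint of this plateau has type $A$ form an open and closed set. So $\deg_GZ_i$ equals $d_+$ for even $i$ and $d_-$ for odd $i$.

By Lemma~\ref{types}(ii) we have $Z_0\supset Z_1\supset\dots\supset Z_n$. Therefore
\begin{equation}\label{odd}
\deg_G(Z_{j-1}\setminus Z_j)=d_++d_-=1\, ,\qquad j=1,\dots,n\, .
\end{equation}
Choose $g^o_j\in Z_{j-1}\setminus Z_j$. For this filling, $\ell x_i$ has type $A$ if $i<j$ and type $B$ if $i\geq j$. Corollary~\ref{wall} gives the stated values of $\DN_{xx}$.
\end{proof}

\begin{remark}
Take $n=3$ and $\Phi$ odd, with $I_{3-i}=-I_i$. Then exchanging the two planes is an isometry of the boundary that does not extend to $g^o_1$. So even on the ball, a filling can break a symmetry of its conformal infinity.

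Also, for $n\geq2$ the number of fillings is not constant along the path of Lemma~\ref{yamabe}. By compactness, $d\Pi$ has a kernel at some filling over this path. Thus the non-degeneracy hypothesis of Lee's perturbation theorem~\cite{Lee} fails for some Poincar\'e--Einstein metric on $\mathbb B^4$ with positive conformal infinity.
\end{remark}

\subsection{General boundary metrics}
It remains to remove the symmetry. We need the following standard parity statement of Borsuk--Smith type.

\begin{lemma}\label{smith}
Let a finite $2$-group $\Gamma$ act smoothly on a manifold $X$ and linearly on a finite-dimensional space $\cV$. Let $F:X\to\cV$ be smooth and equivariant, with $F^{-1}(0)$ compact. Suppose that near $F^{-1}(0)$, each fixed set $X^H$, for $H\subset\Gamma$, has dimension $\dim\cV^H$. Then $F$ and its restriction $X^\Gamma\to\cV^\Gamma$ have the same mod~$2$ degree over $0$.
\end{lemma}

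\begin{proof}
Using a chain of subgroups, each of index two in the next, we reduce to $\Gamma=\mathbb Z_2$. Perturb $F$ equivariantly so that its restriction to $X^\Gamma$ is transverse to $0$. At each of the finitely many fixed zeros, $\Gamma$ acts by $-1$ on the normal spaces to $X^\Gamma$ and $\cV^\Gamma$. These spaces have equal dimension, so a further equivariant perturbation makes $dF$ invertible there. The other zeros lie where the action is free. They can be made transverse equivariantly, and they then come in pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By~\eqref{odd}, every smooth $G$-invariant metric near $\bar g_{\ell,\tau\Phi}$ is positive and has at least $n$ biaxial fillings. By Sard's theorem, applied in a finite-dimensional family as above, we can choose such a metric $\bar g$ to be a regular value of $\Pi^G$. It has finitely many biaxial fillings $g^o_1,\dots,g^o_{n'}$, where $n'\geq n$. They vary smoothly with the $G$-invariant metric $\bar g$, and by compactness no others appear nearby. Their Dirichlet-to-Neumann tensors are $G$-invariant, and they are pairwise distinct by Theorem~\ref{known}(iii). By Theorem~\ref{known}(ii), the differences of their renormalized volumes have non-zero differentials. After moving $\bar g$ slightly, we may assume that these volumes are pairwise distinct.

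Let $Z=\Pi^{-1}(\bar g)$ be the compact set of all fillings of $\bar g$, symmetric or not. We claim that $\Vren(Z)$ has measure zero. Choose a finite-dimensional space $\cV$ of smooth tensors that spans all cokernels along $Z$, with linear coordinates $s_i$. Near $Z$, the preimage of $\bar g+\cV$ is a finite-dimensional manifold. On it, Theorem~\ref{known}(ii) reads $d\Vren=\sum\phi_i\,ds_i$ with smooth $\phi_i$. Along $Z=\{s=0\}$, the function $\Vren-\sum\phi_is_i$ is critical and agrees with $\Vren$. Sard's theorem proves the claim.

Hence there are disjoint open intervals $J_j\ni\Vren(g^o_j)$ whose endpoints are not in $\Vren(Z)$. The set $Y_j$ of fillings in $Z$ with renormalized volume in $J_j$ is open and closed in $Z$. It is $G$-invariant, and $g^o_j$ is its only $G$-fixed point.

Let $\Gamma_\nu\subset G$ be the product of two copies of the standard dihedral group of order $2^\nu$. These groups increase, and their union is dense in $G$. By Theorem~\ref{known}(iii), a filling of $\bar g$ is determined by the tensor $\DN$, and an element of $K$ by the corresponding tensor in $K'$. So either is fixed by $G$ as soon as it is fixed by every $\Gamma_\nu$. At $g^o_j$ we have $K^G=0$, and hence $K^{\Gamma_\nu}=0$ for large $\nu$. For such $\nu$, $g^o_j$ is a regular point of $\Pi^{\Gamma_\nu}$, so it is isolated in $Y_j^{\Gamma_\nu}$. The sets $Y_j^{\Gamma_\nu}\setminus\{g^o_j\}$ are then compact and decreasing, with empty intersection. So for some $\Gamma=\Gamma_\nu$,
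$$
Y_j^\Gamma=\{g^o_j\}\, ,\qquad\deg_\Gamma Y_j^\Gamma=1\, .
$$

Enlarge $\cV$ to be $\Gamma$-invariant. Let $X$ be a small invariant neighborhood of $Y_j$ in the preimage of $\bar g+\cV$, and let $F=\Pi-\bar g$. Each $\Pi^H$ has index zero, so the dimension hypothesis of Lemma~\ref{smith} holds. It follows that $Y_j$ has degree $1$ for the full map $\Pi$.

Thus every smooth metric sufficiently close to $\bar g$ is positive and has, for each $j$, a filling with renormalized volume in $J_j$. These fillings are pairwise non-isometric by~\eqref{vol}. Their Dirichlet-to-Neumann tensors are pairwise distinct by Theorem~\ref{known}(iii).
\end{proof}

\appendix

\section{Proof of Lemma~\ref{mu}}\label{app}

Put
$$
h:=\frac{1-\sigma^2}\sigma\, ,\qquad z:=D\alpha-\sigma=\tfrac12(1+\zeta)-\sigma\, ,\qquad\kappa:=\tfrac14A^3q^{3/2}(1+\sigma)^2\, .
$$
Then $\mu=(2\sigma-1)\kappa$ and $3/q=h\sigma$, and we have the identity
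\begin{equation}\label{alg}
3+\frac{(2+\sigma)(1-2\sigma)}\sigma=2h\, .
\end{equation}
Substituting $\zeta=2z+2\sigma-1$ in the first equation of~\eqref{qeq} gives
$$
\tfrac12D\log q=\xi\, ,\qquad D\sigma=h\xi\, ,\qquad\text{where }\ \xi:=(1-2\sigma)(\sigma+z)-z^2\, .
$$
Using~\eqref{alg} twice, we obtain
\begin{align*}
D\log\kappa&=3(\sigma+z)+\frac{2+\sigma}\sigma\,\xi=2h(\sigma+z)-\frac{2+\sigma}\sigma z^2\, ,\\
D\mu&=\kappa\big[2h\xi+(2\sigma-1)D\log\kappa\big]=-3\kappa z^2\, .
\end{align*}
In particular $|\nabla\mu|=3\kappa\sqrt q\,|z|^2$. The second equation of~\eqref{qeq} gives
$$
\bar Dz=\tfrac12\bar D\zeta-h\bar\xi=-2h\sigma z+\tfrac12(z-\bar z)+h(2\sigma-1+\bar z)\bar z\, .
$$
By~\eqref{D},
$$
\Delta\mu=-3\kappa q\Big[2z\bar Dz+z^2\big(\bar D\log\kappa+2h\sigma-1\big)\Big]\, .
$$
In the bracket, the pure $z^2$ terms have total coefficient $-4h\sigma+1+2h\sigma+2h\sigma-1=0$. All remaining terms contain the factor $|z|^2$. Since $2\sigma-1+z+\bar z=\Re\zeta$, they sum to
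$$
\Delta\mu=3\kappa q|z|^2\Big[1-2h\Re\zeta+\frac{2+\sigma}\sigma|z|^2\Big]\, .
$$
The prefactor is $\sqrt q\,|\nabla\mu|$, and $2h=6/(q\sigma)$. This proves the lemma.\hfill$\square$

\begin{thebibliography}{99}

\bibitem{AMW} O. Aharony, S. Minwalla and T. Wiseman, \emph{Plasma balls in large-$N$ gauge theories and localized black holes}, Class. Quantum Grav. {\bf 23} (2006), 2171--2210.

\bibitem{A1} M. T. Anderson, \emph{$L^2$ curvature and volume renormalization of AHE metrics on 4-manifolds}, Math. Res. Lett. {\bf 8} (2001), 171--188.

\bibitem{A2} M. T. Anderson, \emph{Boundary regularity, uniqueness and non-uniqueness for AH Einstein metrics on 4-manifolds}, Adv. Math. {\bf 179} (2003), 205--249.

\bibitem{A3} M. T. Anderson, \emph{Einstein metrics with prescribed conformal infinity on 4-manifolds}, Geom. Funct. Anal. {\bf 18} (2008), 305--366.

\bibitem{A4} M. T. Anderson, \emph{On the structure of conformally compact Einstein metrics}, Calc. Var. Partial Differential Equations {\bf 39} (2010), 459--489.

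\bibitem{AD} L. Andersson and M. Dahl, \emph{Scalar curvature rigidity for asymptotically locally hyperbolic manifolds}, Ann. Global Anal. Geom. {\bf 16} (1998), 1--27.

\bibitem{Bi} O. Biquard, \emph{Continuation unique \`a partir de l'infini conforme pour les m\'etriques d'Einstein}, Math. Res. Lett. {\bf 15} (2008), 1091--1099.

\bibitem{BGKW} S. Blitz, A. R. Gover, J. Kopi\'nski and A. Waldron, \emph{The Dirichlet-to-Neumann map for Poincar\'e--Einstein fillings}, arXiv preprint, 2023.

\bibitem{Br} G. E. Bredon, \emph{Introduction to Compact Transformation Groups}, Academic Press, 1972.

\bibitem{CG} S.-Y. A. Chang and Y. Ge, \emph{On the problem of filling by a Poincar\'e--Einstein metric in dimension 4}, arXiv:2509.18430.

\bibitem{CGQ} S.-Y. A. Chang, Y. Ge and J. Qing, \emph{Compactness of conformally compact Einstein 4-manifolds II}, Adv. Math. {\bf 373} (2020), 107325.

\bibitem{CS} P. T. Chru\'sciel and W. Simon, \emph{Towards the classification of static vacuum spacetimes with negative cosmological constant}, J. Math. Phys. {\bf 42} (2001), 1779--1817.

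\bibitem{FG} C. Fefferman and C. R. Graham, \emph{The Ambient Metric}, Ann. of Math. Stud. 178, Princeton University Press, 2012.

\bibitem{GSW} G. J. Galloway, S. Surya and E. Woolgar, \emph{On the geometry and mass of static, asymptotically AdS spacetimes, and the uniqueness of the AdS soliton}, Comm. Math. Phys. {\bf 241} (2003), 1--25.

\bibitem{Gr} C. R. Graham, \emph{Dirichlet-to-Neumann map for Poincar\'e--Einstein metrics}, Oberwolfach Rep. {\bf 2} (2005), 2200--2203.

\bibitem{GL} C. R. Graham and J. M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. {\bf 87} (1991), 186--225.

\bibitem{HP} S. W. Hawking and D. N. Page, \emph{Thermodynamics of black holes in anti-de Sitter space}, Comm. Math. Phys. {\bf 87} (1983), 577--588.

\bibitem{HM} G. T. Horowitz and R. C. Myers, \emph{The AdS/CFT correspondence and a new positive energy conjecture for general relativity}, Phys. Rev. D {\bf 59} (1998), 026005.

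\bibitem{Lee} J. M. Lee, \emph{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. {\bf 183} (2006), no. 864.

\bibitem{Li} G. Li, \emph{On uniqueness and existence of conformally compact Einstein metrics with homogeneous conformal infinity}, arXiv:1712.06215.

\bibitem{LQS} G. Li, J. Qing and Y. Shi, \emph{Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. {\bf 369} (2017), 4385--4413.

\bibitem{Lo} J. Loren, \emph{Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e--Einstein compactness}, arXiv:2610.18793.

\bibitem{MWYZ} L. Mazurowski, T. Wang, X. Yao and X. Zhou, \emph{A Poincar\'e--Einstein Liouville theorem and the Yamabe invariant of lens spaces}, arXiv:2611.08957.

\bibitem{Q} J. Qing, \emph{On the rigidity for conformally compact Einstein manifolds}, Int. Math. Res. Not. {\bf 2003}, no. 21, 1141--1153.

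\bibitem{Sm} S. Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. {\bf 87} (1965), 861--866.

\end{thebibliography}

\end{document}
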